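\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Proper actions of nonpositively curved lattices\\ on contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}[thm]{Example}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\G{\Gamma}
\def\CC{{\mathcal C}}
\def\e{\varepsilon}
\def\Min{\operatorname{Min}}
\def\rank{\operatorname{rank}}
\def\graph{\operatorname{graph}}

\begin{document}
\maketitle

\begin{abstract}
The fundamental group $\G$ of a complete $n$-manifold $M$ with finite volume
and curvature $-1\le K\le 0$ acts properly discontinuously on the contractible
manifold $\widetilde M$. Suppose that the metric is real analytic, or that
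$K<0$, or that $M$ has no arbitrarily short closed geodesics (one weaker
condition covers all three cases). We show that

1) $\G$ has no properly discontinuous action on a contractible manifold of
dimension $<n$, and indeed $M$ has no $\pi_1$-injective map to any manifold of
dimension $<n$;

2) there is a compact set off which $M$ cannot be homotoped.

This extends the theorem of Bestvina and Feighn on lattices in semi-simple Lie
groups to variable curvature. For these manifolds it settles a question and a
conjecture of Avramidi, Nguyen Phan and Wu.
\end{abstract}

\section{Introduction}

Let $X$ be a complete simply connected Riemannian $n$-manifold with sectional
curvature $-1\le K\le 0$, and let $\G$ be a torsion-free discrete group of
isometries such that $M=X/\G$ has finite volume. For $\gamma\in\G$ write
$d_\gamma(x)=d(x,\gamma x)$ and $|\gamma|=\inf d_\gamma$, and let $\Min(\gamma)$
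be the set where the infimum is attained. The element $\gamma$ is {\it
parabolic} if this set is empty, and {\it semi-simple} otherwise. Throughout the
paper we assume:
\begin{itemize}
\item[$(*)$] there is $\eta>0$ such that $\Min(\gamma)$ has empty interior
whenever $\gamma\ne1$ and $|\gamma|<\eta$.
\end{itemize}
That is, the parallel copies of a very short closed geodesic never fill an open
set. This clearly holds if $M$ has no arbitrarily short closed geodesics. It
holds if the Ricci curvature is negative on a dense set, since $\Min(\gamma)$
splits off a line. It also holds for every real analytic metric: there
$d_\gamma$ is constant once $\Min(\gamma)$ has interior, and only finitely many
$\gamma$ have constant displacement $\le 1$. Our main result is:

\begin{thm}\label{main}
Every contractible manifold $W$ that carries a properly discontinuous action of
$\G$ has $\dim W\ge n$. The same holds for every group $\G'$ into which $\G$
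coarsely embeds.
\end{thm}

A map $q:\G\to\G'$ is a {\it coarse embedding} if, on any set of pairs,
$q(\gamma)^{-1}q(\gamma')$ takes finitely many values exactly when
$\gamma^{-1}\gamma'$ does. Inclusions of subgroups and quasi-isometries are
examples.

Bestvina and Feighn \cite{BF} proved that a lattice in a connected semi-simple
Lie group $G$ cannot act properly discontinuously on a contractible manifold of
dimension less than $\dim G/K$. Theorem \ref{main} contains their theorem (see
Remark \ref{lie}), and its proof uses neither arithmeticity nor root systems.
Their method was later applied to mapping class groups by Despotovic \cite{De}
and to $S$-arithmetic groups by Schreve \cite{Sc}.

Avramidi, Nguyen Phan and Wu \cite[Question 2]{ANW} asked whether the theorem of
\cite{BF} holds for all finite volume manifolds of bounded nonpositive curvature
with finitely generated fundamental group. They showed that it does when $n\le
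3$, when $n=4$ and $K<0$, and when $X$ is a visibility manifold. To our knowledge
the question was open for every $n\ge5$, even when $K<0$. One difficulty is that
the cross-section of an end need be neither aspherical nor $\pi_1$-injective.
Theorem \ref{main} answers the question in all dimensions under $(*)$. We have
not been able to remove $(*)$, which fails for Gromov's graph manifolds of
infinite type \cite{Gr}; see Remark \ref{star}. The lower curvature bound cannot
be removed: Nguyen Phan \cite{NP} found complete finite volume metrics with $K<0$
on the product of a closed surface with $\R$.

Denote the thin and thick parts of $X$ by
$$T_\e=\{x\mid d_\gamma(x)<\e\text{ for some }\gamma\neq1\},\qquad
X_\e=X\setminus T_\e .$$
Finite volume is used only through the compactness of $X_\e/\G$. Theorem
\ref{main} is a consequence of the following statement of Borsuk--Ulam type, in
which the target need not be contractible.

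\begin{thm}\label{fibers}
There is $\delta>0$ such that every continuous map from $X_\delta$ to a manifold
of dimension $<n$ has fibers of arbitrarily large diameter. In particular, no map
from $M$ to a manifold of dimension $<n$ is injective on $\pi_1$.
\end{thm}

The next theorem proves \cite[Conjecture 5]{ANW} under $(*)$. It is due to Pettet
and Souto \cite{PS} for locally symmetric spaces. For tame $M$ it was shown in
\cite{ANW} when $n\le3$, and when $n=4$ and $K<0$.

\begin{thm}\label{stuck}
Some compact subset of $M$ meets the image of every map $M\to M$ that is
homotopic to the identity.
\end{thm}

The obstruction we use goes back to van Kampen. Its large scale form is due to
Bestvina, Kapovich and Kleiner \cite{BKK}; see also \cite{Yo,Ba}. In \cite{BF} it
is evaluated on an explicit complex built from root subgroups. No such subgroups
are available here, and we study instead $(T_\e\times T_\e)/\G$, the space of
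geodesic segments in $M$ with both ends in the thin part. Fix a $\Z\G$-module
$V$, let $\Delta$ be the diagonal, and put
$$D_j(\e)=H_j\big((T_\e\times T_\e)/\G,\ \Delta/\G;\ V\big).$$
All three theorems follow from:

\begin{thm}\label{vanish}
For every $\e>0$ there is $\delta\in(0,\e]$, independent of $V$, such that
$D_j(\delta)\to D_j(\e)$ is zero for all $j\ge n-1$.
\end{thm}

\begin{example}
Let $V$ be the group algebra of $\G$ over a field. By the K\"unneth formula,
Theorem \ref{vanish} implies that $T_\delta\to T_\e$ is zero on reduced homology
in degrees $\ge\lfloor n/2\rfloor$. This is the half-dimensional vanishing found
by Avramidi and Nguyen Phan \cite{AN}, following \cite{Av}.
\end{example}

Section \ref{sec:red} derives Theorems \ref{main}--\ref{stuck} from Theorem
\ref{vanish}. Section \ref{sec:short} collects what we need about short loops,
and Section \ref{sec:ex} gives two examples and the plan of the argument. Theorem
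\ref{vanish} is proved in Section \ref{sec:proof}, by an induction in which the
two ends of a segment repeatedly exchange roles. This induction is the main new
step. It rests on two geometric lemmas, proved in Sections \ref{sec:A} and
\ref{sec:B}. The first adapts the analog of the rational Tits building
constructed in \cite{AN}. The second is an elementary substitute for the
collapsing theory of \cite{CFG}.

\section{Reduction to Theorem \ref{vanish}}\label{sec:red}

For a pair of $\G$-spaces we write
$H^\G_j(Z,Z')=H_j((Z\times X)/\G,(Z'\times X)/\G;V)$. If $g:S\to T_\e$ is
equivariant, then $\graph g=\{(g(s),s)\}$ is an equivariant deformation retract
of $X\times S$. So the boundary map of the triple is an isomorphism
\begin{equation}\label{graph}
H^\G_{j+1}(X\times S,T_\e\times S)\cong H^\G_j(T_\e\times S,\graph g).
\end{equation}
In particular $D_j(\e)\cong H^\G_{j+1}(X\times T_\e,T_\e\times T_\e)$.

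\begin{proof}[Proof of Theorem \ref{stuck}]
Take $V=\Z/2$, choose $\e$ with $X_\e\ne\emptyset$, and let $\delta$ be given by
Theorem \ref{vanish}. A map that is homotopic to the identity and misses
$X_\delta/\G$ lifts to an equivariant map $g:X\to T_\delta$. By means of
$x\mapsto(x,g(x))$, the inclusion $(X,T_\delta)\to(X,T_\e)$ factors through
$$(X\times T_\delta,T_\delta\times T_\delta)\to(X\times T_\e,T_\e\times T_\e).$$
Hence it is zero on $H_n^\G$. But it takes the fundamental class to the
fundamental class, which is nonzero.
\end{proof}

In the rest of this section we use sheaf cohomology mod 2. Let $E_\e$ be the
quotient of $X_\e\times X_\e\times S^n$ by $(x,y,v)\mapsto(y,x,-v)$, and let
$w\in H^1(E_\e)$ be the class of this double cover. Let $\Phi$ be the family of
closed sets on which $d(x,y)$ is bounded, and write $H^*_\Phi$ for cohomology
with supports in $\Phi$.

\begin{lemma}\label{bu}
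For every $\e$ there is $\delta\le\e$ such that the restriction
$H^i_\Phi(E_\delta)\to H^i_\Phi(E_\e)$ is zero for all $i<n$.
\end{lemma}

\begin{proof}
We first prove this with $X_\e\times X_\e$ in place of $E_\e$. Let $V$ be the
module of all functions $\G\to\Z/2$. As a local system it is the direct image of
the constant sheaf under the covering map. Since $X_\e/\G$ is compact,
\begin{align*}
H^i_\Phi(X_\e\times X_\e)&=H^i_c\big((X_\e\times X_\e)/\G;V\big)\\
&\cong H^\G_{2n-i}(X\times X,\ T_\e\times X\cup X\times T_\e).
\end{align*}
The isomorphism is Poincar\'e--Alexander duality for a closed subset of the
$2n$-manifold $(X\times X)/\G$ \cite[V.9]{Br}, and it is natural in $\e$. We have
$H^\G_j(X\times X,T_\e\times X)=H_j(M,T_\e/\G;V)=0$ for $j>n$. So for $i<n$ the
sequence of the triple and excision embed the displayed group in
$$H^\G_{2n-i-1}(X\times T_\e,T_\e\times T_\e)\cong D_{2n-i-2}(\e).$$
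As $2n-i-2\ge n-1$, Theorem \ref{vanish} applies.

The factor $S^n$ does not change cohomology in degrees $<n$, so in these degrees
the Gysin sequence reads
$$H^{i-1}_\Phi(E_\e)\overset{w}{\longrightarrow}H^i_\Phi(E_\e)\longrightarrow
H^i_\Phi(X_\e\times X_\e).$$
Thus a class of degree $i$ becomes divisible by $w$ after one suitable
restriction. The lemma follows by induction on $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibers}]
Choose $\e$ with a point $x\in X_\e$, and take $\delta$ from Lemma \ref{bu}.
Suppose that the fibers of $f:X_\delta\to W$ have bounded diameters and that
$m=\dim W<n$. After adding a collar we may assume $\partial W=\emptyset$. The
manifold $(W\times W\times S^n)/(\Z/2)$ contains $\Delta\times\R P^n$ as a locally
flat submanifold of codimension $m$. Let $u$ be its mod 2 Thom class. Over a
chart of $W$ the normal bundle is the sum of $m$ copies of the tautological line
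bundle, so $u$ restricts to $w^m\ne0$ on each $\{\text{point}\}\times\R P^n$.

The pullback of $u$ to $E_\delta$ is supported on the pairs with the same image
under $f$, so it lies in $H^m_\Phi(E_\delta)$. It is nonzero on
$\{(x,x)\}\times\R P^n\subset E_\e$. This contradicts Lemma \ref{bu}.

A $\pi_1$-injective map $M\to W$ lifts to a map $X\to\widetilde W$ that is
equivariant for a proper action of $\G$. On the cocompact set $X_\delta$ its
fibers have bounded diameters, which gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $q:\G\to\G'$ be a coarse embedding and let $\G'$ act properly discontinuously
on $W$. Triangulate $X$ equivariantly, take a cocompact subcomplex containing
$X_\delta$, and choose a simplex $e$ in each of its orbits. Every compact subset
of $W$ contracts in a larger one. So we can define a map $f$ from this subcomplex
to $W$, one skeleton at a time, such that $f(\gamma e)\subset q(\gamma)\Omega$
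for a fixed compact set $\Omega$. If $f(\gamma e)$ meets $f(\gamma'e')$, then
$q(\gamma)^{-1}q(\gamma')$ lies in a fixed finite set, and hence so does
$\gamma^{-1}\gamma'$. Thus the fibers of $f$ have bounded diameters, and $\dim
W\ge n$ by Theorem \ref{fibers}.
\end{proof}

\begin{remark}\label{lie}
Let $\G'$ be a lattice in a connected semi-simple Lie group $G$. Up to finite
index and finite kernel, $\G'$ is a central extension by $\Z^k$ of a torsion-free
lattice $\G_1$ acting on a symmetric space $X_1$ of noncompact type, and $\dim
G/K=\dim X_1+k$ (use \cite[Section 3]{BF} and Selberg's lemma). If $G$ has finite
center then $k=0$. In general the real class of the extension is a combination
of K\"ahler classes, which are bounded \cite{CO}, so $\G'$ is quasi-isometric to
$\G_1\times\Z^k$ \cite{Ge}. Theorem \ref{main} for $X=X_1\times\R^k$ now gives
\cite[Theorem 1.1]{BF}.
\end{remark}

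\section{Short loops}\label{sec:short}

Our references for nonpositive curvature are \cite{BGS} and \cite[II.6,
II.7]{BH}. Displacement functions are convex, and nearest point projections to
closed convex sets are 1-Lipschitz. A nontrivial power of a parabolic element is
parabolic.

A finitely generated virtually nilpotent subgroup $U\subset\G$ has cohomological
dimension equal to its Hirsch rank, so $\rank U\le n$. A subgroup of the same
rank has finite index. We write $U\preceq U'$ if $U\cap U'$ has finite index in
$U$. Let $N\subset U$ be nilpotent of finite index. By \cite[\S7]{BGS}, the
semi-simple elements of $N$ form a central subgroup $N_s$, and if $N\neq N_s$
then the center of $N$ contains a parabolic element. Define the {\it parabolic
rank}
$$p(U)=\rank N-\rank N_s.$$
It does not depend on $N$, it is monotone under $\preceq$, and it is positive
exactly when $U$ contains a parabolic element. In that case we call $U$ a {\it
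cusp group}. If a subgroup $P\subset U$ is not a cusp group, then $P\preceq N_s$
and so
\begin{equation}\label{ss}
\rank P\le\rank U-p(U).
\end{equation}

Let $\G_\rho(x)$ be the group generated by all $\gamma$ with $d_\gamma(x)\le\rho$.
The Margulis lemma \cite[\S8]{BGS} provides $\mu\in(0,1]$ and an integer $I$,
depending only on $n$, such that $\G_\mu(x)$ has a normal nilpotent subgroup of
index dividing $I$. For $\rho\le\mu$ let $N$ be the intersection of this subgroup
with $\G_\rho(x)$. It is generated by words of length $<2I$ in the generators of
$\G_\rho(x)$, and it has class $\le n$. Taking iterated commutators, we get a
constant $C_0=C_0(n)\geq 1$ with the following property.
\begin{itemize}
\item[(M)] The group $N$, and each quotient $N_i/N_{i+1}$ of its lower central
series, is generated by elements that move $x$ at most $C_0\rho$. In particular,
if $N\ne1$ then one such element is nontrivial and central in $N$.
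\end{itemize}

The next lemma is the only place where $(*)$ is used. It is obvious when $M$ has
no arbitrarily short closed geodesics. The idea of moving away from a minimal set
comes from the finiteness theorems in \cite{Gr,BGS}; compare also \cite{CCR}.

\begin{lemma}\label{parabolic}
For every $\delta\in(0,\mu]$ there is $\delta'>0$ such that $\G_\delta(x)$ is a
cusp group for all $x\in T_{\delta'}$.
\end{lemma}

\begin{proof}
Let $A\subset\G$ be a finitely generated abelian group of semi-simple elements.
By the Flat Torus Theorem, $\Min A=\bigcap_{a\in A}\Min(a)$ is a nonempty closed
convex set, and it splits off $\R^{\rank A}$, on which $A$ acts by translations.
Put $c(A)=\rank A-\dim\Min A$. If $B\subset A$ then $c(B)\le c(A)$.

Moreover, equality implies $\Min B=\Min A$. Indeed, each $a\in A$ then has a
power $a^m\in B$ with $m\ge1$. Compose $a|\Min B$ with the translation by $-1/m$
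times the translation vector of $a^m$. The result is an isometry of $\Min B$ that
fixes $\Min A$, a convex subset of the same dimension, so it is the identity.
Thus $d_a$ is constant on $\Min B$.

For a multiple $J$ of $I$ with $J\delta\le\mu$, let
$A(x,\delta,J)=\langle g^J\mid d_g(x)\le\delta\rangle$. This group is nilpotent.
Call $(\delta,J,(x_i))$ {\it bad} if the injectivity radius of $M$ at $x_i$ tends
to $0$ and the groups $A_i=A(x_i,\delta,J)$ contain no parabolic elements. They
are then abelian. If the lemma fails, there are bad triples. Choose one for which
$c(A_i^I)$ is independent of $i$ and as small as possible, where $A_i^I$ is the
group of $I$-th powers.

The groups $A_i^I$ contain elements $\gamma_i\ne1$ with $|\gamma_i|\to0$. By $(*)$
we may assume that $Z_i=\Min A_i^I$ has empty interior. So $x_i$ lies on a
geodesic ray $r_i$ all of whose points project to the point $r_i(0)\in Z_i$. If
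an isometry preserves $Z_i$, its displacement is nondecreasing along $r_i$. Hence
the groups
$$A_i(t)=\langle a\in A_i\mid d_a(r_i(t))\le\mu\rangle$$
decrease with $t$. They equal $A_i$ when $r_i(t)=x_i$. For large $t$ the
generators $a$ of $A_i(t)$ have bounded displacement on $r_i$. Then $a^I$ has
constant displacement on $r_i$, so $r_i\subset\Min A_i(t)^I$ and
$c(A_i(t)^I)<c(A_i^I)$. Let $t_i$ be the last time at which
$c(A_i(t)^I)=c(A_i^I)$, and let $y_i=r_i(t_i)$. Then $\Min A_i(t_i)^I=Z_i$.

The injectivity radius at $y_i$ tends to $0$. Otherwise, after conjugating and
passing to a subsequence, the $y_i$ are bounded and $A_i(t_i)$ is independent of
$i$. Then so is $Z_i$, and the $\gamma_i$ move a point of this set by amounts
tending to $0$, which is impossible.

Now suppose $d_g(y_i)\le\delta/(2I)$. The element $g^I$ and the group
$A_i(t_i)^I$ lie in a nilpotent subgroup of $\G_\mu(y_i)$, where semi-simple
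elements are central. So $g^I$ preserves $Z_i$, and $d_{g^I}(x_i)\le
d_{g^I}(y_i)\le\delta/2$. It follows that $g^{IJ}\in A_i$, and this element moves
$y_i$ less than $\mu$. Therefore $A(y_i,\delta/(2I),IJ)\subset A_i(t)$ for some
$t>t_i$. The triple $(\delta/(2I),IJ,(y_i))$ is thus bad, and a subsequence of it
contradicts minimality.
\end{proof}

\begin{lemma}\label{gap}
For every $\lambda\in(0,\mu]$ there is $\delta>0$ with the following property. For
each $x\in X$ there is a group $U\supset\G_\delta(x)$ that is commensurated by
all $g$ with $d_g(x)\le1$ and satisfies $U\preceq\G_\lambda(y)$ whenever
$d(x,y)\le1$.
\end{lemma}

\begin{proof}
Choose $m$ so that among any $m+1$ points of a ball of radius $2$ in $X$ there
are two within distance $\lambda$. Put $\lambda'=\min\{\lambda,1/(mC_0)\}$. If
$d_\gamma(x)\le1/m$ and $d(x,y)\le1$, then $y,\gamma y,\dots,\gamma^my$ lie in
$B(x,2)$, so a positive power of $\gamma$ lies in $\G_\lambda(y)$. Positive powers
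of the generators of a nilpotent group generate a subgroup of finite index. So
(M) gives $\G_{\lambda'}(x)\preceq\G_\lambda(y)$.

Let $\delta_{n+1}=\lambda$, $\delta_i=\delta_{i+1}'$ and $\delta=\delta_0$. For
some $i\le n$ the groups $U=\G_{\delta_i}(x)$ and $\G_{\delta_{i+1}}(x)$ have the
same rank. If $d_g(x)\le1$ then
$gUg^{-1}=\G_{\delta_i}(gx)\preceq\G_{\delta_{i+1}}(x)\preceq U$, and the ranks
agree. So this $U$ works.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}
Let $M=\Sigma\times\R^{n-2}/\Z^{n-2}$, where $\Sigma$ is a hyperbolic surface with
cusps. For small $\e$ the components of $T_\e$ are products of horodisks with
$\R^{n-2}$. The stabilizers of two different components intersect in $\Z^{n-2}$.
So each component of $(T_\e\times T_\e)/\G$ either retracts to the diagonal or is
homotopy equivalent to an $(n-2)$-torus. Thus the range $j\ge n-1$ in Theorem
\ref{vanish} is sharp.
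\end{example}

\begin{example}
Let $\Sigma$ be the thrice punctured sphere, and let $\chi:\pi_1\Sigma\to\R$ be a
homomorphism that is irrational on a peripheral element $u$. Let
$\G=\pi_1\Sigma\times\Z$ act on ${\mathbb H}^2\times\R$ by
$(g,m)(z,t)=(gz,t+\chi(g)+m)$. No nontrivial element of $\langle u\rangle\times\Z$
has translation length $0$, and the shortest loop changes infinitely often as $x$
moves out the cusp. Far out, $\G_\delta(x)=\langle u\rangle\times\Z$ contains the
semi-simple element $(1,1)$ of length $1$, which preserves every cusp. This is why
we count with $p(U)$ rather than with the rank, and why we will identify nested
groups of equal parabolic rank.
\end{example}

Here is the plan for the general case. The thin part has two simplicial models.
In the first we remember only chains of cusp groups, so the region of parabolic
rank $\le k$ has dimension $\le k-1$. In the second we collapse the short loops in
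a cross-section, so the region of parabolic rank $\ge k$ has dimension $\le
n-1-k$. Consider a cycle of pairs $(x,y)$ of dimension $\ge n-1$ in which $y$ has
parabolic rank $\le k$. Use the first model for $y$ and the second for $x$. Since
$$(k-1)+(n-1-k)<n-1,$$
we can arrange that $x$ has parabolic rank $\le k-1$, except on a part of the
cycle that can be pushed into the diagonal. Now exchange $x$ and $y$ and repeat.

\section{Proof of Theorem \ref{vanish}}\label{sec:proof}

From now on maps and homotopies between $\G$-spaces are equivariant. The letter
$S$ denotes a free $\G$-complex with finitely many orbits of cells. In the other
$\G$-complexes below the cells are convex polytopes, and the stabilizer of a cell
fixes it pointwise.

\subsection{The cuspidal complex $\CC$}

In Section \ref{sec:A} we assign to each cusp group $U$ a point
$\zeta(U)\in\partial X$ such that $\zeta(gUg^{-1})=g\zeta(U)$ and
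\begin{equation}\label{merge}
\zeta(U)=\zeta(U')\quad\text{if } U\preceq U'\text{ and }p(U)=p(U').
\end{equation}
Let $\CC$ be the simplicial complex whose vertices are the pairs
$v(U)=(\zeta(U),p(U))$ and whose simplices are the sets
$\{v(U_1),\dots,v(U_d)\}$ with $U_1\preceq\dots\preceq U_d$. By \eqref{merge},
distinct vertices of a simplex have distinct values of $p$. So the full
subcomplex $\CC_k$ on the vertices with $p\le k$ satisfies
$$\dim\CC_k\le k-1,\qquad\CC_0=\emptyset,\qquad\CC_n=\CC .$$

\subsection{Two lemmas}

\begin{lemA}
For each $\e>0$ one can assign to every map $\alpha:S\to\CC$ a homotopy class
$\alpha^\flat$ of maps $S\to T_\e$. It depends only on the homotopy class of
$\alpha$, is natural in $S$, is compatible with the inclusions $T_\delta\subset
T_\e$, and has the following properties.
\begin{enumerate}
\item Let $z:S\to T_\e$ be a map. If each $\alpha(s)$ is fixed by some
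$\gamma\ne1$ with $d_\gamma(z(s))<\e$, then $z$ represents $\alpha^\flat$.
\item Let $Z$ be a $\G$-complex whose cell stabilizers are cusp groups. Then
$(\alpha f)^\flat=(\beta f)^\flat$ for all maps $f:S\to Z$ and
$\alpha,\beta:Z\to\CC$.
\end{enumerate}
\end{lemA}

Classes in $H_*^\G$, and relations among them, are carried by complexes such as
$S$. So in homology we may treat $\flat$ as if it were a map $\CC\to T_\e$.

\begin{lemB}
For each $\rho\in(0,\mu]$ there are $\lambda\in(0,\rho]$ and a locally finite
invariant open cover of $X$ with the following properties. Here $G_O$ is the
stabilizer of a member $O$.
\begin{enumerate}
\item Distinct translates of a member are disjoint.
\item If $x\in O$, then $G_O$ is generated by elements that move $x$ at most
$\rho$, it contains $\G_\lambda(x)$, and $O\subset G_O\cdot B(x,\rho)$.
\item If $d+1$ distinct members have a common point, then the intersection of
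their stabilizers has rank $\le n-d$.
\end{enumerate}
\end{lemB}

We postpone both proofs, and first use the lemmas to construct the collapsed
cross-section.

\begin{lemma}\label{section}
For every $\e$ there are $\delta\le\e$, a $\G$-complex $Q=Y\cup Y'$, where $Y$ and
$Y'$ are invariant subcomplexes with intersection $L$, and maps
$\pi:(X,T_\delta)\to(Q,Y)$ and $\omega:Y\to\CC$ such that:
\begin{itemize}
\item[(a)] every map $z:S\to T_\delta$ represents $(\omega\pi z)^\flat$ in $T_\e$;
\item[(b)] the stabilizer $G_c$ of a cell $c$ of $L$ is finitely generated and
virtually nilpotent, and $\dim c+\rank G_c\le n-1$;
\item[(c)] $\omega(c)\subset\CC_{p(G_c)}$ for every closed cell $c$ of $L$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma B with $C_0\rho<\e$. Let $Q$ be the nerve of the cover, and define
$\pi$ by an invariant partition of unity. The stabilizer of a simplex $e$ is
$G_e=\bigcap_{O\in e}G_O$. Among the finite intersections of groups $G_O$, where
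$O$ ranges over the vertices for which $e\cup\{O\}$ is a simplex, let $U(e)$ be one
of least rank. Up to commensurability it is the largest group that is $\preceq$
all of these $G_O$. Its class is therefore equivariant in $e$, and
$$U(e')\preceq U(e)\preceq G_e\qquad\text{for }e'\subset e .$$

Let $\delta_1$ be the number that Lemma \ref{gap} provides for $\lambda$. By Lemma
\ref{parabolic} there is $\delta\le\e$ such that $\G_{\delta_1}(x)$ is a cusp group
for all $x\in T_\delta$. Call a vertex $O$ {\it deep} if it meets $T_\delta$.

{\it Claim.} If $O$ is deep, then $U(O)$ is a cusp group.

Take $x\in O\cap T_\delta$ and let $U\supset\G_{\delta_1}(x)$ be as in Lemma
\ref{gap}. It is commensurated by $G_O$. Any member $O'$ that meets $O$ contains a
point $gy$ with $g\in G_O$ and $d(x,y)\le1$. Thus $U\preceq
gUg^{-1}\preceq\G_\lambda(gy)\subset G_{O'}$. So $U\preceq U(O)$, which proves the
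claim.

Let $Y$, $Y'$ and $L$ be the subsets of $Q$ where the sum of the barycentric
coordinates of the deep vertices is $\ge\frac12$, $\le\frac12$ and $=\frac12$,
respectively. Their cells are their intersections with the simplices of $Q$.
Clearly $\pi(T_\delta)\subset Y$. A cell $e\cap L$ has dimension $\dim e-1$ and
stabilizer $G_e$, so (b) follows from Lemma B. If $e$ meets $Y$ then it has a deep
vertex, and $U(e)$ is a cusp group. Send the barycenters of $e\cap Y$ and $e\cap
L$ to $v(U(e))$. This defines a simplicial map $\omega$ on the barycentric
subdivision of $Y$, and it satisfies (c).

For $x\in T_\delta$, the point $\omega\pi(x)$ lies in a simplex whose vertices are
of the form $v(U)$ with $U\preceq\G_\rho(x)$. The central element in (M)
centralizes a subgroup of finite index in each such $U$, so it fixes
$\omega\pi(x)$. It moves $x$ less than $\e$. Now (a) follows from Lemma A(1).
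\end{proof}

\subsection{The induction}

\begin{prop}\label{induct}
For $0\le k\le n$ and every $\e$ there is $\delta\le\e$ such that the composition
$$\Psi_k:H^\G_{j+1}(X\times\CC_k,T_\delta\times\CC_k)
\overset{\partial}{\longrightarrow}H^\G_j(T_\delta\times\CC_k)
\overset{1\times\flat}{\longrightarrow}D_j(\e)$$
is zero for all $j\ge n-1$ and all $V$.
\end{prop}

\begin{proof}
There is nothing to prove for $k=0$. Let $k\ge1$, and let $\e_1$ be the number
that the proposition provides for $k-1$ and $\e$. Apply Lemma \ref{section} to
$\e_1$ to get $\delta$, $Q$, $\pi$ and $\omega$. Let $\xi$ be a class in the domain
of $\Psi_k$.

By excision, $(\pi\times1)_*\xi$ comes from $(Y'\times\CC_k,L\times\CC_k)$. So
$(\pi\times1)_*\partial\xi\in H_j^\G(Y\times\CC_k)$ comes from a class $a\in
H_j^\G(Z)$, where $Z=L\times\CC_k$. Define $\alpha,\beta:Z\to\CC$ by
$\alpha(l,\tau)=\omega(l)$ and $\beta(l,\tau)=\tau$. By Lemma \ref{section}(a),
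$\Psi_k(\xi)$ is the image of $a$ under $(\alpha^\flat,\beta^\flat)$.

Let $Z_1$ be the union of the closed cells $c\times\sigma$ of $Z$ with
$\omega(c)\subset\CC_{k-1}$. Let $Z_2$ be the union of the cells whose stabilizer
is a cusp group. Both are subcomplexes.

{\it Claim.} $H_j^\G(Z,Z_1\cup Z_2)=0$ for $j\ge n-1$.

Let $c\times\sigma$ be a cell outside $Z_1\cup Z_2$, with stabilizer $P\subset
G_c$. Then $p(G_c)\ge k$ by Lemma \ref{section}(c), and hence $\rank P\le\rank
G_c-k$ by \eqref{ss}. Therefore
\begin{align*}
\dim(c\times\sigma)+\rank P&\le(n-1-\rank G_c)+(k-1)+(\rank G_c-k)\\&=n-2 .
\end{align*}
In the spectral sequence of the filtration by skeleta, the orbit of this cell
contributes to degree $j$ a homology group of $P$ in degree
$j-\dim(c\times\sigma)>\rank P$. That group is zero, and the claim follows.

So $a$ is carried by a cocompact subcomplex $S=S_1\cup S_2$ of $Z\times X$ with
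$S_i\subset Z_i\times X$. Regard $\alpha,\beta$ as maps on $S$, and let $x,y:S\to
T_{\e_1}$ represent $\alpha^\flat,\beta^\flat$. They are homotopic on $S_2$ by
Lemma A(2). By homotopy extension we may assume that $x=y$ on $S_2$. Then
$\Psi_k(\xi)=(x,y)_*a_1$, where $a_1$ is the image of $a$ in
$$H_j^\G(S,S_2)=H_j^\G(S_1,S_1\cap S_2).$$

Exchanging the factors is an automorphism of $D_j(\e)$, so it is enough to show
that $(y,x)_*a_1=0$. On $S_1$ the map $(y,x)$ is the composition
$$S_1\overset{(y,1)}{\longrightarrow}T_{\e_1}\times S_1
\overset{1\times x}{\longrightarrow}T_\e\times T_\e ,$$
and the first map takes $S_1\cap S_2$ into $\graph x$. By \eqref{graph}, the class
$(y,1)_*a_1$ is the boundary of some $\xi_1\in H^\G_{j+1}(X\times
S_1,T_{\e_1}\times S_1)$. Since $x$ represents $\alpha^\flat$ and
$\alpha(S_1)\subset\CC_{k-1}$, we conclude that
$(y,x)_*a_1=\Psi_{k-1}((1\times\alpha)_*\xi_1)=0$.
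\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Let $\e_1$ be given by Proposition \ref{induct} for $k=n$ and $\e$, and apply Lemma
\ref{section} to $\e_1$. By part (a) of that lemma, the map
$$D_j(\delta)\cong H^\G_{j+1}(X\times T_\delta,T_\delta\times T_\delta)\to D_j(\e)$$
equals $\Psi_n\circ(1\times\omega\pi)_*$. This is zero for $j\ge n-1$.
\end{proof}

\section{Proof of Lemma A}\label{sec:A}

The use of canonical points at infinity for commensurability classes of abelian
groups, and the fact that flowing toward them leads into the thin part, are taken
from \cite{AN}, which builds on \cite{BGS}. We need a variant that satisfies
\eqref{merge}, so we give the details.

Fix $o\in X$. For $\xi\in\partial X$ let $h_\xi$ be the Busemann function with
$h_\xi(o)=0$, and let $g^t_\xi:X\to X$ move each point a distance $t\ge0$ toward
$\xi$. The map $g_\xi^t$ is 1-Lipschitz and commutes with the isometries that fix
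$\xi$. In this section, self-maps of $X$ are not assumed to be equivariant.

\subsection{The point $\zeta(U)$}

Let $\gamma$ be parabolic. As $t$ decreases to $|\gamma|$, the projection of $o$ to
the convex set $C_t=\{d_\gamma\le t\}$ tends to infinity. Let
$\Lambda(\gamma)\subset\partial X$ be its set of accumulation points. This set does
not depend on $o$, because projections are 1-Lipschitz. For
$\xi\in\Lambda(\gamma)$, the function $h_\xi$ is a limit of functions
$d(\cdot,C_t)-d(o,C_t)$, since the gradients converge. A 1-Lipschitz map $\psi$
that commutes with $\gamma$ takes each $C_t$ into itself. Hence
\begin{equation}\label{mono}
h_\xi\circ\psi\le h_\xi .
\end{equation}

If $\gamma'$ is semi-simple and commutes with $\gamma$, then
\begin{equation}\label{twist}
\Lambda(\gamma\gamma')=\Lambda(\gamma).
\end{equation}
To see this, assume $\gamma'\ne1$ and take the base point in
$\Min(\gamma')=\R\times B$. Its projection to $C_t$ stays in $\Min(\gamma')$, since
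the projection commutes with $\gamma'$. On $\R\times B$ the element $\gamma$ is the
product of a translation and an isometry $\bar\gamma$ of $B$. So the points we
obtain are the projections to the sets $\R\times\{d_{\bar\gamma}\le s\}$. The same
is true for $\gamma\gamma'$, with the same $\bar\gamma$.

Now let $U$ be a cusp group, $N\subset U$ a nilpotent subgroup of finite index, and
$A$ the center of $N$. Put
$$\Lambda(U)=\bigcap_{m\ge1}\ \overline{\bigcup\{\Lambda(\gamma^{m!})\mid
\gamma\in A\text{ parabolic}\}} .$$
This is a nested intersection of nonempty compact sets, and it is unchanged when
$A$ is replaced by a subgroup of finite index. Roots in $N$ are unique, so a
subgroup $N'$ of finite index has center $A\cap N'$. Thus $\Lambda(U)$ depends
only on the commensurability class of $U$.

Suppose $U\preceq U'$ and $p(U)=p(U')$. Choose nilpotent subgroups of finite index
with $N\subset N'$. Then $NN'_s$ has finite index in $N'$, and its center is
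$AN'_s$. So $\Lambda(U)=\Lambda(U')$ by \eqref{twist}. To obtain \eqref{merge} it
now suffices to define $\zeta(U)$ in terms of the set $\Lambda(U)$.

Let $F=F_U=\max\{h_\xi\mid\xi\in\Lambda(U)\}$. This function is convex and
1-Lipschitz. By \eqref{mono},
\begin{equation}\label{monoF}
F\circ\psi\le F\quad\text{for every 1-Lipschitz $\psi$ that commutes with $A$.}
\end{equation}
In particular $F$ is invariant under the centralizer of $A$. The {\it slope} of
$\xi\in\partial X$ is $\lim F(g_\xi^t(x))/t$. It depends on neither $x$ nor $o$.
The uniqueness argument in the next lemma is standard.

\begin{lemma}\label{slope}
There is a unique point $\zeta(U)$ of least slope, and this slope $-\kappa$ is
negative. Consequently $F(g^t_{\zeta(U)}(x))\le F(x)-\kappa t$ for all $x$ and
$t\ge0$.
\end{lemma}

\begin{proof}
By \eqref{mono}, $A$ fixes each $\xi'\in\Lambda(U)$, so we may take
$\psi=g^t_{\xi'}$ in \eqref{mono}. Hence at any point the unit vectors $-\nabla
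h_\xi$, $\xi\in\Lambda(U)$, have pairwise nonnegative inner products. Let $v$ be the
shortest vector in their convex hull. It is a convex combination of at most $n+1$
of them, so $|v|\ge c=(n+1)^{-1/2}$. Also $\langle-\nabla h_\xi,v\rangle\ge|v|^2$
for all $\xi\in\Lambda(U)$. Thus at every point $F$ has derivative $\le-c$ in some
unit direction.

It follows that the minimum $m(R)$ of $F$ on the closed ball $B(o,R)$ is attained
on the boundary and is $\le-cR$. The function $m$ is convex and $m(0)=0$, so
$m(R)/R$ increases to a limit $-\kappa\le-c$. All slopes are $\ge-\kappa$. Along a
segment from $o$ to a minimum point we have $F\le-\kappa\, d(o,\cdot)$ by
convexity, so a limit of such segments is a ray of slope $-\kappa$.

Suppose two rays from $o$ of slope $-\kappa$ make an angle $\vartheta>0$. The
midpoint of their points at time $t$ lies within $t\cos(\vartheta/2)$ of $o$, and
there $F\le-\kappa t$. This contradicts $m(R)/R\to-\kappa$. The last assertion
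follows from the convexity of $F$ along rays.
\end{proof}

\subsection{The flows}

Write $\tau\in\CC$ as $\sum t_i(\zeta_i,p_i)$ with $p_1<\dots<p_d$, and for $R\ge0$
define
$$\varphi^R_\tau=g^{t_dR}_{\zeta_d}\circ\dots\circ g^{t_1R}_{\zeta_1}:X\to X .$$
These maps are 1-Lipschitz, they depend continuously on $(\tau,R)$, and
$\gamma\varphi_\tau^R\gamma^{-1}=\varphi^R_{\gamma\tau}$. In particular
$\varphi^R_\tau$ commutes with the stabilizer of $\tau$.

\begin{lemma}\label{deep}
Let $U_1\preceq\dots\preceq U_d$ be cusp groups, let $\Omega\subset X$ be compact,
and let $\e>0$. The following holds for all large $R$. If $\tau=\sum t_iv(U_i)$,
and $\psi$ is a 1-Lipschitz map that commutes with every $U_i$ for which $t_i>0$,
then $\psi\varphi^R_\tau(\Omega)\subset T_\e$.
\end{lemma}

\begin{proof}
Choose nested nilpotent subgroups of finite index $N_i\subset U_i$. Their centers
$A_i$ commute with one another. So each $A_i$ fixes every $\zeta(U_l)$ and commutes
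with every factor of $\varphi_\tau^R$. Fix a finite generating set of each $A_i$,
and let $b$ bound the displacements of all these generators on $\Omega$.

The function $F_{U_i}$ is bounded below on the set of $x\in X_\e$ that are moved at
most $b$ by the generators of $A_i$. Indeed, write $x=gx_0$ with $x_0$ in a fixed
compact set. The conjugates $g^{-1}ag$ of the generators then lie in a fixed finite
set. So $g$ lies in one of finitely many right cosets of the centralizer of $A_i$,
and this centralizer preserves $F_{U_i}$.

Now let $z\in\Omega$ and $x=\psi\varphi_\tau^R(z)$, and choose $i$ with
$t_i\ge1/d$. The generators of $A_i$ move $x$ at most $b$. By \eqref{monoF} and
Lemma \ref{slope}, $F_{U_i}(x)\le F_{U_i}(z)-\kappa_iR/d$ with $\kappa_i>0$. For
large $R$ this forces $x\notin X_\e$.
\end{proof}

\begin{proof}[Proof of Lemma A]
Given $\alpha:S\to\CC$, choose an equivariant map $z:S\to X$. By Lemma \ref{deep}
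with $\psi=1$, the map $s\mapsto\varphi^R_{\alpha(s)}(z(s))$ has image in $T_\e$ for
all large $R$. Let $\alpha^\flat$ be its homotopy class. The same construction on
$S\times[0,1]$ shows that $\alpha^\flat$ is independent of $z$ and depends only on
the homotopy class of $\alpha$. Naturality and compatibility are clear.

In (1), the element $\gamma$ commutes with $\varphi^R_{\alpha(s)}$, so it moves
$\varphi^R_{\alpha(s)}(z(s))$ less than $\e$ for every $R\ge0$. Increasing $R$ from
$0$ gives the required homotopy.

For (2), subdivide $Z$ barycentrically. The vertices $u_0,\dots,u_d$ of a simplex
are then ordered so that their stabilizers satisfy $P_0\supset\dots\supset P_d$. Let
$\sigma:Z\to\CC$ be the simplicial map $u_i\mapsto v(P_i)$. It suffices to show that
$(\alpha f)^\flat=(\sigma f)^\flat$.

For $u=\sum t_iu_i$, cut $[0,1]$ into consecutive intervals $J_0,\dots,J_d$ of
lengths $t_0,\dots,t_d$, and put
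$$u^-=\sum2\,|J_i\cap[0,\tfrac12]|\,u_i,\qquad
u^+=\sum2\,|J_i\cap[\tfrac12,1]|\,u_i .$$
The maps $u\mapsto u^\pm$ are equivariant and linearly homotopic to the identity.
If $u_i$ occurs in $u^+$, then only vertices $u_l$ with $l\le i$ occur in $u^-$. So
$P_i$ fixes $u^-$, and hence it fixes $\alpha(u^-)$. Write $u=f(s)$ and
$z'(s)=\varphi^R_{\sigma(u^+)}(z(s))$. By Lemma \ref{deep}, for large $R$ we have
$$\varphi^{R'}_{\alpha(u^-)}(z'(s))\in T_\e\qquad\text{for all $s\in S$ and all
$R'\ge0$.}$$
This map represents $(\sigma f)^\flat$ when $R'=0$ and $(\alpha f)^\flat$ when $R'$ is
large.
\end{proof}

\section{Proof of Lemma B}\label{sec:B}

For $\lambda\le\mu$ let $M(r,\lambda)\subset M$ be the image of
$\{x\in X\mid\rank\G_\lambda(x)\ge r\}$. We first show that this set looks at most
$(n-r)$-dimensional on scales larger than $\lambda$. Constants $C$ depend only on
$n$.

\begin{lemma}\label{count}
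Let $\rho\le\mu$, $0<s\le1$ and $C_0\lambda\le s\rho$. A $2s\rho$-separated subset
$E$ of $M(r,\lambda)$ that lies in a ball of radius $\rho$ has at most $Cs^{r-n}$
points.
\end{lemma}

\begin{proof}
Lift $E$ to a ball of radius $\rho$ in $X$. Let $x$ be one of the lifted points, and
let $N\subset\G_\lambda(x)$ be as in (M). The finite set $\Sigma_i=\{g\in N_i\mid
d_g(x)\le s\rho\}$ spans $(N_i/N_{i+1})\otimes\Q$. Choose a basis
$a_{i1},a_{i2},\dots$ from $\Sigma_i$ whose determinant is largest in absolute value.
By Cramer's rule, all elements of $\Sigma_i$ have coordinates in $[-1,1]$.

Let $m=\lceil1/s\rceil$ and consider the products
$$g=\prod_l a_{1l}^{2k_{1l}}\cdot\prod_l a_{2l}^{2k_{2l}}\cdots,\qquad 0\le k_{il}<m .$$
There are at least $m^r$ of them, and $d(x,gx)\le2nms\rho\le4n\rho$. If the exponents
of $g$ and $g'$ first differ in the $i$-th block, then $g^{-1}g'$ lies in $N_i$ and
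has a coordinate of absolute value $\ge2$. So $d(gx,g'x)>s\rho$.

Doing this for each point of $E$ gives an $s\rho$-separated set of at least $|E|m^r$
points in a ball of radius $(4n+1)\rho$ in $X$. By volume comparison, $|E|m^r\le
Cs^{-n}$.
\end{proof}

\begin{lemma}\label{ff}
There is $\theta=\theta(n)\in(0,1)$ such that for all $\rho\le\mu$ and $0\le r\le n$
the set $M(r,\theta\rho)$ has a cover by sets of diameter $\le\rho$, at most $n-r+1$
of which meet any ball of radius $\theta\rho$.
\end{lemma}

\begin{proof}
We use the projection method of Federer and Fleming. Let $\{x_v\}$ be a maximal
$\rho/8$-separated subset of $M$. Normalize the functions
$\max\{0,\rho/4-d(\cdot,x_v)\}$ to have sum $1$. They define a map $f$ from $M$ to a
simplicial complex $P$ with vertices $v$, which we give the $\ell^1$-metric. By
Bishop--Gromov, $\dim P\le C$ and $f$ is $C/\rho$-Lipschitz.

By downward induction on $d\ge n-r$ we find constants $\theta_d$ and $\ell_d$,
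depending only on $n$ and $r$, and an $\ell_d/\rho$-Lipschitz map
$f_d:M(r,\theta_d\rho)\to P^{(d)}$ such that the support of $f_d(x)$ is contained in
that of $f(x)$. We start with $f$ itself.

Suppose $d>n-r$, and put $\theta_{d-1}=\min\{\theta_d,s/C_0\}$ with $s$ to be chosen.
The points of $M(r,\theta_{d-1}\rho)$ that $f_d$ sends to the interior of a given
$d$-simplex lie in a ball of radius $\rho/4$. By Lemma \ref{count}, their images are
covered by $Cs^{r-n}$ balls of radius $2\ell_ds$. The $s$-neighborhoods of these balls
have total $d$-volume $O(s)$. So for a small $s$, depending only on $n$ and $\ell_d$,
the simplex has a point at distance $\ge s$ from these images and from its boundary.
Project radially from this point to the boundary. Outside the $s$-ball about the
point, the projection is uniformly Lipschitz and moves each point by at most a
bounded multiple of its distance to the boundary. So the projections in the various
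simplices fit together to a uniformly Lipschitz map. Composing it with $f_d$ gives
$f_{d-1}$.

Take $\theta\le\theta_{n-r}$ with $2\theta\ell_{n-r}<1/(n+1)$, for all $r$. Let $B_v$ be
the subset of $M(r,\theta\rho)$ where the $v$-coordinate of $f_{n-r}$ is $\ge1/(n+1)$.
These sets form a cover and have diameter $\le\rho$. If $x\in M(r,\theta\rho)$ lies in
a ball of radius $\theta\rho$ that meets $B_v$, then $v$ is in the support of
$f_{n-r}(x)$. There are at most $n-r+1$ such $v$.
\end{proof}

\begin{proof}[Proof of Lemma B]
Put $\rho_n=\rho/12$, $\lambda_r=\theta\rho_r$ and $\rho_{r-1}=\lambda_r/100$. Let
${\mathcal U}_r$ be the cover of $M(r,\lambda_r)$ given by Lemma \ref{ff} at scale
$\rho_r$, with empty sets discarded. We combine these covers from the top down.

Let ${\mathcal W}_n={\mathcal U}_n$, and say that its members have {\it type} $n$.
Given ${\mathcal W}_{r+1}$, form ${\mathcal W}_r$ as follows. A member of ${\mathcal
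U}_r$ at distance $<\lambda_r$ from a member of ${\mathcal W}_{r+1}$ is merged into
one such member, which keeps its type. The remaining members of ${\mathcal U}_r$ are
added as new members of type $r$. They are disjoint from $M(r+1,\lambda_{r+1})$.

{\it Claim.} An open ball of radius $\lambda_r/2$ meets at most $n-r+1$ members of
${\mathcal W}_r$.

If the ball meets no member of ${\mathcal W}_{r+1}$, this follows from the choice of
${\mathcal U}_r$. Otherwise every member of ${\mathcal U}_r$ that meets it has been
merged. So the members of ${\mathcal W}_r$ that meet it come from members of
${\mathcal W}_{r+1}$ that meet the concentric ball of radius
$\lambda_r/2+2\rho_r<\lambda_{r+1}/2$. By induction there are at most $n-r$ of those.

Let $\mathcal W$ be the open cover of $M$ by the $\lambda_0/4$-neighborhoods of the
members of ${\mathcal W}_0$. In passing from ${\mathcal W}_r$ to $\mathcal W$, a
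member grows by at most $\lambda_0/4+\sum_{l<r}2\rho_l<\lambda_r/2$. So $\mathcal W$ is
locally finite, and each point lies in at most $n-r+1$ members of type $\ge r$.

Let $B\in\mathcal W$ have type $r$, and let $b\in X$ be a lift of a point of the
member of ${\mathcal U}_r$ from which $B$ arose. The group $G=\G_{8\rho_r}(b)$ has rank
$\le r$: this is automatic for $r=n$, and otherwise it holds because
$8\rho_r\le\lambda_{r+1}$. Let $O_0$ be the part of the preimage of $B$ in the open
ball $B(b,2\rho_r)$. It maps onto $B$. Put $O=G\cdot O_0$. The translates of these sets
$O$ form the required cover.

Indeed, if $\gamma O$ comes within $4\rho_r$ of $O$, then $\gamma\in G$. This gives (1)
and local finiteness. It also shows that $G_O=G$, and that $\G_\lambda(x)\subset G_O$
for $x\in O$ and $\lambda=\rho_0$. If $x\in O_0$, then the generators of $G$ move $x$ at
most $12\rho_r\le\rho$, and $O\subset G\cdot B(x,\rho)$. Conjugating by $G$ gives (2) for
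all $x\in O$. Finally, suppose that $d+1$ distinct members have a common point, and let
$r$ be the least of their types. They lie over distinct members of $\mathcal W$, so
$d\le n-r$. One of their stabilizers has rank $\le r\le n-d$, which proves (3).
\end{proof}

\begin{remark}\label{star}
The proofs apply whenever the conclusion of Lemma \ref{parabolic} holds. When it
fails, $\CC$ would also need vertices for groups of short semi-simple elements, with
their minimal sets in place of the points $\zeta(U)$. For such groups we know no
substitute for \eqref{merge}. Nor do we know whether finite generation of $\G$, or
tameness of $M$, implies the conclusion of Lemma \ref{parabolic}.
\end{remark}

\noindent
{\bf Question:} Does Theorem \ref{vanish} hold without $(*)$?

\end{document}
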